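# Lam's reduced random walk in all types, and the Ayyer–Linusson conjectures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve Lam's reduced random walk on every irreducible affine Weyl group, with the Kac labels or the dual Kac labels as rates. The stationary law of its finite part is the law of the initial direction of a uniform element of a level-zero crystal. This extends the Ferrari–Martin theorem to all types. Every joint cumulant of the displacement is a finite expression in the weights and energies of such crystals. This gives the limiting direction in all types, and the covariance matrix of the currents of the multispecies TASEP on a ring. In type A we also give a formula for all finite-window correlations, and use it to prove all five conjectures of Ayyer and Linusson.

## 1. Introduction

### 1.1 The model

Let $\Phi$ be an irreducible reduced crystallographic root system spanning a Euclidean space $V$ of dimension $r$. It has simple roots $\alpha_1,\dots,\alpha_r$, fundamental weights $\omega_i$, Weyl vector $\rho$, and Weyl group $W$ with longest element $w_0$.

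Let $\theta$ be either the highest root or the highest short root, and normalize $(\theta,\theta)=2$. Put $\alpha_0=-\theta$ and $s_0=s_\theta$. Define positive integers $c_i$ by
$$c_0=1,\qquad \sum_{i=0}^r c_i\alpha_i^\vee=0. \tag{1}$$
The maps $s_1,\dots,s_r$ and $x\mapsto s_\theta x+\theta$ generate an affine Weyl group. For the highest root this is the affine Weyl group of $\Phi$, and the $c_i$ are its dual Kac labels. For the highest short root it is the affine Weyl group of $\Phi^\vee$, and the $c_i$ are its Kac labels. These are the two weightings proposed by Lam [Lam, Remark 5].

The *reduced random walk* starts in the fundamental alcove. It crosses a wall of type $i$ at rate $c_i$, but never crosses a hyperplane twice. It eventually stays in one Weyl chamber, so as in [Lam] we confine it to the dominant chamber. Write its position as the affine map $x\mapsto wx+Y$. The dynamics is then [Lam, §3, with $w$ inverted]:

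> If $w\alpha_i<0$, then $w\to ws_i$ at rate $c_i$. If moreover $i=0$, then $Y\to Y+w\theta$ at the same time.

The chain on $W$ is irreducible [Lam, Proposition 1]. Let $\zeta$ be its stationary law. By Lam's argument, $\zeta$ also gives the law of the final chamber of the unconfined walk. Put
$$\Lambda(\xi)=\lim_{t\to\infty}t^{-1}\log \mathbb E\,e^{(\xi,Y_t)},\qquad \kappa_k(\lambda_1,\dots,\lambda_k)=\partial_{\lambda_1}\cdots\partial_{\lambda_k}\Lambda(0).$$
By the standard theory of finite Markov chains, $Y_t/t\to\psi$ almost surely, where $(\lambda,\psi)=\kappa_1(\lambda)$. Moreover $(Y_t-t\psi)/\sqrt t$ is asymptotically Gaussian with covariance $\kappa_2$.

In type $A_{n-1}$ all rates are 1, and $w=w_1\cdots w_n$ is the *multispecies TASEP on a ring*: cyclically adjacent letters $w_i>w_{i+1}$ swap at rate 1. The number $(\omega_k,Y_t)$ is the integrated current of letters $\le k$ through one bond.

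### 1.2 What was known

*Stationary law.* Lam asked for a description of $\zeta$ for every $W$. His computations suggested that, with the weights above, $\zeta(w)/\zeta(w_0)$ is an integer [Lam, Problem 1, Remark 1]. In type A the answer is given by the multiline queues of Ferrari and Martin [FM], which Kuniba, Maruyama and Okado [KMO] interpreted as crystals. Mandelshtam and Valencia-Porras [MV] recently used crystals to treat type C with dual Kac labels.

*Direction.* Ayyer and Linusson [AL] proved Lam's conjecture that $\psi$ is parallel to $\rho$ in type A. Aas, Ayyer, Linusson and Potka [AALP] treated types B, C and D case by case.

*Fluctuations.* For one species on a ring, the variance was found in [DEM] and all cumulants in [DL]. For two species there are Bethe ansatz results [DE, Ca1]. Finn and Vanicat [FV] conjectured that the cumulant generating function of the open ASEP is a large-degree limit of Koornwinder polynomials.

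*Correlations.* Ayyer and Linusson computed two-point correlations and most nearest-neighbour three-point correlations, giving finite versions of results in [AAV]. They stated five conjectures [AL, 7.4 and 8.2–8.5] and asked for an explanation of the independence behind them. Decreasing words were treated in [AaL], the identity permutation in [Aas], and two blocks filling the whole ring in [AS]. To my knowledge the five conjectures have remained open.

### 1.3 Results for all types

For a dominant integral weight $\lambda=\sum n_i\omega_i$, let $B(\lambda)$ be the set of projected level-zero Lakshmibai–Seshadri paths of shape $\lambda$, recalled in §2. It is a finite set of piecewise linear paths $b:[0,1]\to V$. Each path has a weight $\operatorname{wt}b=b(1)$, an initial direction $\iota(b)=b'(0^+)\in W\lambda$, and an energy $D(b)$.

Naito and Sagaki [NS1] proved that $B(\lambda)\cong\bigotimes_i B(\omega_i)^{\otimes n_i}$ as crystals, and that $B(\omega_i)$ is the crystal of the fundamental module $K_i$ of the corresponding quantum affine algebra. In type A we have $K_i=\bigwedge^i\mathbb C^n$, and $B(\lambda)$ is in bijection with a set of multiline queues.

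**Theorem A (stationary law).** *If $w$ has law $\zeta$ and $b$ is uniform in $B(\lambda)$, then $w^{-1}\lambda$ and $\iota(b)$ have the same law. Moreover*
$$\zeta(w_0)=\prod_{i=1}^r\frac1{\dim K_i},\qquad \frac{\zeta(w)}{\zeta(w_0)}=\#\{b\in B(\rho):\iota(b)=w^{-1}\rho\}.$$

Next define numbers $m_k(\lambda)$ by
$$M_\lambda(\varepsilon)=\frac1r\,\frac{\sum_{b\in B(\lambda)}|\operatorname{wt}b|^2e^{-\varepsilon D(b)}}{\sum_{b\in B(\lambda)}e^{-\varepsilon D(b)}}=\sum_{k\ge1}m_k(\lambda)\,\varepsilon^{k-1}.$$

**Theorem B (all cumulants).** *On dominant integral weights, $m_k$ is a polynomial of degree at most $k$. Its homogeneous part of degree $k$ is $\kappa_k(\lambda,\dots,\lambda)/k!$. Hence, for dominant integral $\lambda_1,\dots,\lambda_k$,*
$$\kappa_k(\lambda_1,\dots,\lambda_k)=\sum_{I\subseteq\{1,\dots,k\}}(-1)^{k-|I|}\,m_k\Big(\sum_{i\in I}\lambda_i\Big). \tag{2}$$
*In particular, the velocity is given by*
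$$(\omega_i,\psi)=\frac1{r\dim K_i}\sum_{\nu}|\nu|^2, \tag{3}$$
*where $\nu$ runs over the weights of $K_i$ with multiplicity. In type $A_{n-1}$ the covariance is, for $k\le l$,*
$$\kappa_2(\omega_k,\omega_l)=\frac{2}{n(n-1)}\sum_{j\ge1}j(j+l-k)\,\frac{\binom n{k-j}\binom n{l+j}}{\binom nk\binom nl}. \tag{4}$$

When $\theta$ is the highest root, $\sum_b q^{D(b)}x^{\operatorname{wt}b}$ is the Macdonald polynomial $P_\lambda(x;q,0)$ [LNSSS]. Theorem B therefore proves a totally asymmetric analogue of the Finn–Vanicat prediction, cumulant by cumulant.

In type A, (3) reads $(\omega_k,\psi)=k(n-k)/(n(n-1))$. This is the theorem of [AL] that $\psi$ is parallel to $\rho$. The exceptional types are tabulated in §4.

### 1.4 Results on correlations

Now take type $A_{n-1}$ and let $w$ have law $\zeta$. A *word* is a sequence of distinct letters from $\{1,\dots,n\}$. For words of equal length, write $u'\preceq u$ if
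$$\#\{l\le i:u'_l\ge c\}\le\#\{l\le i:u_l\ge c\}\quad\text{for all } i,c.$$
This is a partial order, and on permutations it is the Bruhat order. By Möbius inversion, the numbers $\mathbb P(w_1\cdots w_k\preceq u)$ determine the law of $w_1\cdots w_k$.

With $(j)_l=j(j-1)\cdots(j-l+1)$, put
$$f_j(x)=\sum_{l=0}^{j-1}\frac{(j)_{l+1}}{(n)_{l+1}}(1-x)^l,\qquad \pi_if=\frac{x_if-x_{i+1}\,s_if}{x_i-x_{i+1}},$$
where $s_i$ exchanges $x_i$ and $x_{i+1}$.

**Theorem C (all correlations).** *Let the word $u$ have letters $j_1<\dots<j_k$. Write $u_i=j_{\tau(i)}$, and let $\tau=s_{i_1}\cdots s_{i_m}$ be a reduced expression in $S_k$. Then*
$$\mathbb P(w_1\cdots w_k\preceq u)=\Big[\pi_{i_m}\cdots\pi_{i_1}\,f_{j_1}(x_1)\cdots f_{j_k}(x_k)\Big]_{x_1=\dots=x_k=1}.$$
*In particular, for $j_1<\dots<j_k$,*
$$\mathbb P(w_1\le j_1,\dots,w_k\le j_k)=\frac{j_1}{n}\cdots\frac{j_k}{n}.$$

A *pattern* is a sequence of specified letters and wildcards. A wildcard matches any letter.

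**Theorem D (independence).** *Let $u$ be a word of length $k$ with letters $\le a$. Consider a pattern of length $l\le n-k$ with $p$ wildcards, all of whose specified letters are $\ge a+p+2$. Then the events*
$$\{w_1\cdots w_k=u\}\quad\text{and}\quad\{w_{k+1}\cdots w_{k+l}\text{ matches the pattern}\}$$
*are independent. Moreover, Conjectures 7.4, 8.2, 8.3, 8.4 and 8.5 of [AL] all hold.*

Theorems A and B concern the rates (1). These include equal rates for the groups of types A and C. We make no claim about equal rates in the other types.

The proofs rest on an exchange relation of $q$KZ type. Such relations are a standard tool for exclusion processes [CGW, Ca2], and the idea of extracting cumulants from a $q$KZ equation comes from [FV].

## 2. Paths and the exchange relation

### 2.1 Generators

Put $\chi_0=1$ and $\chi_i=0$ for $i\ge1$. For $\xi\in V$, define a $W\times W$ matrix $L_i(\xi)$ as follows. Row $w$ is zero if $w\alpha_i>0$. Otherwise it has the entry $-1$ in column $w$ and the entry $e^{\chi_i(\xi,w\theta)}$ in column $ws_i$.

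Let $L(\xi)=\sum_i c_iL_i(\xi)$, and let $\mathbf 1$ be the all-ones column vector. Then $\mathbb E\,e^{(\xi,Y_t)}$ is the entry of $e^{tL(\xi)}\mathbf 1$ at the identity. So $\Lambda(\xi)$ is the Perron eigenvalue of $L(\xi)$. It is simple and analytic in $\xi$.

For dominant $\lambda$, define $W\lambda\times W\lambda$ matrices $L_i^\lambda(\varepsilon)$ similarly. Row $\mu$ is zero if $(\mu,\alpha_i)\ge0$. Otherwise it has $-1$ in column $\mu$ and $e^{\chi_i\varepsilon(\mu,\theta)}$ in column $s_i\mu$. Let $Q_\lambda$ be the 0–1 matrix of the map $w\mapsto w^{-1}\lambda$. Then
$$L_i(\varepsilon\lambda)\,Q_\lambda=Q_\lambda\,L_i^\lambda(\varepsilon). \tag{5}$$
Indeed, for $\mu=w^{-1}\lambda$ we have $(\mu,\alpha_i)=(\lambda,w\alpha_i)$. If this number is nonzero, it has the sign of $w\alpha_i$, and the two sides agree in row $w$. If it is zero, then $s_i\mu=\mu$ and the exponential factor is 1, so row $w$ vanishes on both sides.

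In particular $w^{-1}\lambda$ is an irreducible Markov chain with generator $\sum_i c_iL_i^\lambda(0)$.

### 2.2 Level-zero paths

Let $\hat V=V\oplus\mathbb R\delta$ and $\hat\alpha_i=\alpha_i+\chi_i\delta$. Define
$$\hat s_i(\nu+k\delta)=\nu+k\delta-(\nu,\alpha_i^\vee)\hat\alpha_i.$$
Then $\hat V$ is the level-zero weight space of the affine Kac–Moody algebra with Cartan matrix $((\alpha_j,\alpha_i^\vee))_{0\le i,j\le r}$.

Let $\hat B(\lambda)$ be the set of paths $[0,1]\to\hat V$ obtained from $t\mapsto t\lambda$ by Littelmann's root operators $\tilde e_i,\tilde f_i$, $0\le i\le r$. Let $B(\lambda)$ be the set of their projections to $V$. For $\eta\in\hat B(\lambda)$ with projection $b$, put $H_i(t)=(b(t),\alpha_i^\vee)$. We use the following facts from [Lit, §§1, 2, 4].

**(P1)** Each $\eta$ is a Lakshmibai–Seshadri path of shape $\lambda$. In particular, its velocities project into $W\lambda$, and their $\delta$-coordinates are nondecreasing in $t$. Each break time $t$ satisfies $t(\mu,\beta^\vee)\in\mathbb Z\setminus\{0\}$ for some $\mu\in W\lambda$ and $\beta\in\Phi$.

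**(P2)** The value $H_i(1)$ and all local minima of $H_i$ are integers. Let $m=\min H_i$. If $m=0$, then $\tilde e_i\eta$ is undefined. Otherwise let $t_1$ be the first time at which $H_i=m$, and let $t_0$ be the last earlier time at which $H_i=m+1$. Then $\tilde e_i$ applies $\hat s_i$ to the velocities on $[t_0,t_1]$. This raises $m$ by 1 and adds $\hat\alpha_i$ to the endpoint. The partial inverse $\tilde f_i$ can be applied exactly $H_i(1)-m$ times.

By (P1), $B(\lambda)$ is finite. By (P2), the root operators descend to it. Define
$$D(b)=\text{the $\delta$-coordinate of }\ \eta(1)-\eta'(0^+).$$
This is minus the degree function of [NS2].

The value $D(b)$ does not depend on the lift $\eta$. Suppose that $\eta$ and $\eta+F\delta$ both lie in $\hat B(\lambda)$. The root operators commute with adding $F\delta$ and act transitively, so $\eta+kF\delta\in\hat B(\lambda)$ for all $k\in\mathbb Z$. By (P1) all these paths have convex $\delta$-coordinate. Hence $F$ is linear, and adding $F\delta$ does not change $D$.

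The set $B(\lambda)$ is a disjoint union of $i$-strings $b_0,\dots,b_\ell$. Here $\tilde e_ib_0$ is undefined, $b_k=\tilde f_i^{\,k}b_0$, and $\ell=(\operatorname{wt}b_0,\alpha_i^\vee)$. The next lemma is Littelmann's string property, with the energy recorded.

**Lemma 1.** *Let $\mu=\iota(b_0)$. Then $(\mu,\alpha_i)\ge0$, and one of the following holds.*

(a) *For all $k$, we have $\iota(b_k)=\mu$ and $D(b_k)=D(b_0)-\chi_ik$.*

(b) *We have $(\mu,\alpha_i)>0$. For all $k\ge1$, we have $\iota(b_k)=s_i\mu$ and $D(b_k)=D(b_0)-\chi_ik+\chi_i(\mu,\alpha_i^\vee)$.*

*Proof.* For $b_k$ we have $\min H_i=-k$. Taking $k=0$ gives $(\mu,\alpha_i)\ge0$. By (P2), $\tilde e_i$ can change the initial velocity only if $t_0=0$. This forces $m=-1$ and a negative initial slope of $H_i$. So only the step from $b_1$ to $b_0$ can change the initial velocity, and it then does so by $\hat s_i$. The formulas for $D$ follow by taking $\delta$-coordinates. ∎

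### 2.3 The exchange relation

For $h\in V$ and $\varepsilon\in\mathbb R$, define a row vector $\Psi(h)$ indexed by $W\lambda$:
$$\Psi_\mu(h)=\sum_{b:\ \iota(b)=\mu}T(b),\qquad T(b)=e^{(\operatorname{wt}b,\,h)-\varepsilon D(b)}.$$
Put $a_i(h)=(\alpha_i,h)-\chi_i\varepsilon$ and $\sigma_ih=h-a_i(h)\alpha_i^\vee$.

**Proposition 2.** *For $0\le i\le r$,*
$$\Psi(\sigma_ih)=\Psi(h)\Big(1+\big(1-e^{a_i(h)}\big)L_i^\lambda(\varepsilon)\Big). \tag{6}$$

*Proof.* The relation is linear in $\Psi$, so we check it on each $i$-string. Write $a=a_i(h)$. Replacing $h$ by $\sigma_ih$ changes $a$ to $-a$ and multiplies $T(b_0)$ by $e^{-\ell a}$.

In case (a), $T(b_k)=T(b_0)e^{-ka}$. The sum over the string is therefore unchanged. Row $\mu$ of $L_i^\lambda$ is zero, so (6) holds.

In case (b), let $\gamma=e^{\chi_i\varepsilon(\mu,\alpha_i^\vee)}$. This is the $(s_i\mu,\mu)$ entry of $L_i^\lambda$. The string contributes $T(b_0)$ to $\Psi_\mu$, and it contributes
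$$R=\gamma^{-1}T(b_0)\sum_{k=1}^\ell e^{-ka}$$
to $\Psi_{s_i\mu}$. Under $\sigma_i$ the first contribution changes by $T(b_0)(e^{-\ell a}-1)=(1-e^a)\gamma R$. The second becomes $e^aR=R-(1-e^a)R$. This is (6). ∎

## 3. Proof of Theorem A

**Lemma 3.** *If a smooth function $\Psi$ satisfies (6) with $\varepsilon=0$ for all $i$, then $\Psi(0)\sum_ic_iL_i^\lambda(0)=0$.*

*Proof.* The terms of (6) that are linear in $h$ give $\partial_{\alpha_i^\vee}\Psi(0)=\Psi(0)L_i^\lambda(0)$. Multiply by $c_i$, sum over $i$, and use (1). ∎

At $\varepsilon=0$, the entry $\Psi_\mu(0)$ counts the paths with initial direction $\mu$. By Lemma 3 these counts form a stationary vector of the irreducible chain $w^{-1}\lambda$. This proves the first assertion.

Now take $\lambda=\rho$. Since $|B(\rho)|=\prod_i\dim K_i$, it remains to show that exactly one path has initial direction $-\rho$. There is at least one, because $\zeta(w_0)>0$.

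For $i\ge1$, relation (6) gives $\Psi_{-\rho}(s_ih)=e^{(\alpha_i,h)}\Psi_{-\rho}(h)$. Hence $e^{(\rho,h)}\Psi_{-\rho}(h)$ is $W$-invariant, and the set
$$\Gamma=\{\operatorname{wt}b+\rho:\iota(b)=-\rho\}$$
is $W$-stable. If $\gamma\in\Gamma$ is antidominant, then $|\gamma-\rho|^2\ge|\gamma|^2+|\rho|^2$. On the other hand every path has Euclidean length $|\rho|$, so $|\gamma-\rho|\le|\rho|$. Thus $\Gamma=\{0\}$. A path of constant speed $|\rho|$ that ends at $-\rho$ is straight, and so it is unique. ∎

## 4. Proof of Theorem B

We construct a formal power series $G(\varepsilon,\xi)$, independent of $\lambda$, such that
$$\varepsilon M_\lambda(\varepsilon)=G(\varepsilon,\varepsilon\lambda)\ \text{ for all dominant integral }\lambda,\qquad G(0,\xi)=\Lambda(\xi). \tag{7}$$

**Step 1: a difference equation.** Put $i_1=0$, and write $s_\theta=s_{i_N}\cdots s_{i_2}$ with $i_2,\dots,i_N\ge1$. Since $\sigma_0h=s_\theta h-\varepsilon\theta$, we have
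$$\sigma_{i_N}\cdots\sigma_{i_1}h=h+\varepsilon\theta.$$
Let $h_0=z\theta$, $h_k=\sigma_{i_k}h_{k-1}$ and $\gamma_k=a_{i_k}(h_{k-1})$. The $\gamma_k$ are linear forms in $(z,\varepsilon)$ that do not depend on $\lambda$. Define
$$S(z,\varepsilon,\xi)=\prod_{k=1}^N\Big(1+(1-e^{\gamma_k})L_{i_k}(\xi)\Big),$$
with the factors ordered from left to right. Define $S^\lambda(z,\varepsilon)$ in the same way from the matrices $L_i^\lambda(\varepsilon)$. By (6),
$$\Psi((z+\varepsilon)\theta)=\Psi(z\theta)\,S^\lambda(z,\varepsilon). \tag{8}$$

When $\varepsilon=0$, we have $\sum_k\gamma_k\alpha_{i_k}^\vee=h_0-h_N=0$ and $\gamma_1=-2z$. Up to scale, (1) is the only linear relation among the $\alpha_i^\vee$. Hence $\sum_{k:\,i_k=i}\gamma_k=-2zc_i$ for each $i$, and so
$$S(z,0,\xi)=1+2zL(\xi)+O(z^2). \tag{9}$$
Also $S(z,\varepsilon,0)\mathbf 1=\mathbf 1$.

**Step 2: a universal solution.** Let $\mathbb F=\mathbb R((z))$ be the field of formal Laurent series. We claim that there are a unique row vector $p$ and a unique scalar $g$ over $\mathbb F[[\varepsilon,\xi]]$ with
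$$p\mathbf 1=1,\qquad g(z,\varepsilon,\xi)\,p(z+\varepsilon,\varepsilon,\xi)=p(z,\varepsilon,\xi)\,S(z,\varepsilon,\xi). \tag{10}$$
The shift in $z$ is understood as a Taylor expansion in $\varepsilon$.

Multiplying by $\mathbf 1$ shows that necessarily $g=pS\mathbf 1$. Let subscripts denote homogeneous components in $(\varepsilon,\xi)$, and let $U$ be the space of row vectors with sum zero. Right multiplication by $(S_0-1)/(2z)$ maps every row vector into $U$. By (9), its value at $z=0$ is $L(0)$, which is invertible on $U$ by irreducibility. Hence $S_0-1$ is invertible on $U$ over $\mathbb F$.

In degree 0, equation (10) says that $p_0\mathbf 1=1$, $g_0=1$ and $p_0(S_0-1)=0$. This has a unique solution.

In degree $k\ge1$ we need $p_k\in U$. Then $p_kS_0\mathbf 1=0$, so $g_k$ involves only $p_0,\dots,p_{k-1}$. The equation becomes $p_k(S_0-1)=R_k$. Here $R_k$ is the degree-$k$ part of $(pS\mathbf 1)\,p(z+\varepsilon)-pS$, computed with $p$ replaced by $p_0+\dots+p_{k-1}$. This vector lies in $U$, so $p_k$ exists and is unique. The claim follows.

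The same argument gives uniqueness over $\mathbb F[[\varepsilon]]$ for the analogue of (10) with $S^\lambda$ in place of $S$. By (5), the pair $(pQ_\lambda,g)$ specialized at $\xi=\varepsilon\lambda$ solves that equation. By (8), a solution is also obtained by dividing $\Psi(z\theta)$ by
$$Z_\lambda(z,\varepsilon)=\Psi(z\theta)\mathbf 1.$$
Therefore
$$p(z,\varepsilon,\varepsilon\lambda)\,Q_\lambda=\frac{\Psi(z\theta)}{Z_\lambda(z,\varepsilon)},\qquad g(z,\varepsilon,\varepsilon\lambda)=\frac{Z_\lambda(z+\varepsilon,\varepsilon)}{Z_\lambda(z,\varepsilon)}. \tag{11}$$

**Step 3: there are no poles in $z$.** For regular $\lambda$, the matrix $Q_\lambda$ is invertible. Since $Z_\lambda(0,0)>0$, equation (11) shows that $p(z,\varepsilon,\varepsilon\lambda)$ contains no negative powers of $z$.

For $j>0$, the coefficient of $z^{-j}\varepsilon^k$ in $p(z,\varepsilon,\varepsilon\lambda)$ is a polynomial in $\lambda$, namely the dehomogenization of $[z^{-j}]p_k$. It vanishes on all regular dominant integral weights, so it vanishes identically. Thus $p$, and hence $g$, has entries in $\mathbb R[[z,\varepsilon,\xi]]$.

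**Step 4: the eigenvalue.** Set $\varepsilon=0$. By (9),
$$g(z,0,\xi)=1+2z\,\beta(\xi)+O(z^2),\qquad \beta(\xi)=p(0,0,\xi)L(\xi)\mathbf 1.$$
Equation (10) now reads $p(S-g)=0$. Divide by $2z$ and set $z=0$, which Step 3 allows. This gives
$$p(0,0,\xi)L(\xi)=\beta(\xi)\,p(0,0,\xi).$$
So $\beta$ is a formal root of the characteristic polynomial of $L(\xi)$, and $\beta(0)=0$. Since 0 is a simple eigenvalue of $L(0)$, there is only one such root. Hence $\beta$ is the Taylor series of $\Lambda$.

**Step 5: proof of (7).** Define
$$G(\varepsilon,\xi)=\frac12\Big[\partial_z\,\frac{\varepsilon\partial_z}{e^{\varepsilon\partial_z}-1}\,\log g\Big]_{z=0},$$
where the fraction is expanded as a power series in $\varepsilon\partial_z$. Step 4 gives $G(0,\xi)=\Lambda(\xi)$. By (11) we have $\log g(z,\varepsilon,\varepsilon\lambda)=(e^{\varepsilon\partial_z}-1)\log Z_\lambda$. Therefore
$$G(\varepsilon,\varepsilon\lambda)=\frac\varepsilon2\,\partial_z^2\log Z_\lambda\big|_{z=0}.$$

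The second derivative is the variance of $(\operatorname{wt}b,\theta)$ when $b$ is drawn with probability proportional to $e^{-\varepsilon D(b)}$. By (6) for $i\ge1$, the law of $\operatorname{wt}b$ is $W$-invariant. Since $W$ acts irreducibly on $V$, this law is centered and has scalar covariance. The variance is therefore $(\theta,\theta)M_\lambda(\varepsilon)=2M_\lambda(\varepsilon)$. This proves (7).

**Step 6: the formulas.** Taking the coefficient of $\varepsilon^k$ in (7) shows that $m_k$ is a polynomial of degree at most $k$ whose degree-$k$ part is that of $\Lambda$. Formula (2) follows by taking $k$ successive finite differences. Formula (3) is the case $k=1$.

For (4), let $e_j$ be the elementary symmetric polynomials in $n$ variables, and put $T_j=e_{k-j}e_{l+j}$. By [LNSSS] and the formula for two-row Kostka–Foulkes polynomials,
$$\sum_{b\in B(\omega_k+\omega_l)}q^{D(b)}x^{\operatorname{wt}b}=\sum_{j\ge0}q^j(T_j-T_{j+1}).$$
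At $q=e^{-\varepsilon}$ this equals $T_0-\varepsilon\sum_{j\ge1}T_j+O(\varepsilon^2)$.

Put $v_k=k(n-k)/(n(n-1))$. The mean of $|\operatorname{wt}|^2/r$ over the monomials of $T_j$ is $v_{k-j}+v_{l+j}$. Hence
$$m_2(\omega_k+\omega_l)=\sum_{j\ge1}\frac{T_j(1,\dots,1)}{T_0(1,\dots,1)}\,(v_k+v_l-v_{k-j}-v_{l+j}).$$
The last factor equals $2j(j+l-k)/(n(n-1))$. Finally $m_2(\omega_k)=0$, because the graded character $e_k$ of $B(\omega_k)$ does not depend on $q$. Now (2) gives (4). ∎

**Examples.** In type $A_1$ one finds
$$M_\omega=\frac12,\qquad M_{2\omega}=\frac4{3+e^{-\varepsilon}},\qquad M_{3\omega}=\frac12+\frac4{2+e^{-\varepsilon}+e^{-2\varepsilon}}.$$
Formula (2) gives the cumulants $\frac12,\frac14,\frac18$. This is correct, since $(\omega,Y_t)$ is half a rate-one Poisson process up to a bounded error. In type $D_4$, formula (3) gives $\frac14,\frac{12}{29},\frac14,\frac14$, in agreement with [AALP].

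**The exceptional types.** Let $\mathfrak g$ be the simple Lie algebra with root system $\Phi$. An irreducible $\mathfrak g$-constituent of $K_i$, with highest weight $\nu$ and dimension $d$, contributes $d\,(\nu,\nu+2\rho)/\dim\mathfrak g$ to $r^{-1}\sum|\operatorname{wt}|^2$. The known characters of the $K_i$ [HKOTY, HKOTT, Her] then give the following velocities. The numbering is Bourbaki's, and each denominator is $\dim K_i$.

| $\Phi$ | $(\omega_1,\psi),\dots,(\omega_r,\psi)$ |
|---|---|
| $G_2$, $\theta$ long | $\frac27,\ \frac8{15}$ |
| $G_2$, $\theta$ short | $\frac68,\ \frac{36}{29}$ |
| $F_4$, $\theta$ long | $\frac{18}{53},\ \frac{1080}{1703},\ \frac{132}{299},\ \frac6{26}$ |
| $F_4$, $\theta$ short | $\frac{48}{79},\ \frac{4296}{3732},\ \frac{312}{378},\ \frac{12}{27}$ |
| $E_6$ | $\frac6{27},\ \frac{24}{79},\ \frac{156}{378},\ \frac{2148}{3732},\ \frac{156}{378},\ \frac6{27}$ |
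| $E_7$ | $\frac{36}{134},\ \frac{372}{968},\ \frac{5400}{10451},\ \frac{479952}{640871},\ \frac{21144}{36080},\ \frac{684}{1673},\ \frac{12}{56}$ |
| $E_8$ | $\frac{1560}{4124},\ \frac{103320}{185877},\ \frac{8412480}{11315621},\ \frac{29706692280}{26994988264},\ \frac{295111800}{328909133},\ \frac{2515980}{3658621},\ \frac{16320}{34752},\ \frac{60}{249}$ |

In $E_8$ the ratios $(\omega_i,\psi)/(\omega_i,\rho)$ are unequal, but they agree to within 2%. This makes precise Lam's observation that his conjecture is "close to holding" outside type A.

## 5. Proof of Theorem C

This section uses Lemma 3 but no path model. We construct a solution of the exchange relation directly.

Let $e_k=e_k(x_1,\dots,x_n)$ and $y_i=1/x_i$. Let $P_k[i]$ be the sum of the monomials of $e_k$ that contain $x_i$. Then $P_1[i]=x_i$, $P_n[i]=e_n$ and $P_k[i]+y_iP_{k+1}[i]=e_k$. Solving this recursion from either end gives
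$$P_k[i]=x_i\sum_{l=0}^{k-1}e_{k-1-l}\,(-x_i)^l=\sum_{l=0}^{n-k}e_{k+l}\,(-y_i)^l. \tag{12}$$

Put $\bar\pi_i=\pi_i-1$, so that $\bar\pi_if=(f-s_if)/(x_i/x_{i+1}-1)$. Both families of operators satisfy the braid relations. Both $\pi_i$ and $\bar\pi_i$ commute with multiplication by $s_i$-invariant functions. Define polynomials $F_w$, for $w\in S_n$, by
$$F_{\mathrm{id}}=\prod_{k=1}^nP_k[k],\qquad F_{ws_i}=\bar\pi_iF_w\quad\text{if }w_i<w_{i+1}\ \ (1\le i<n). \tag{13}$$
A related product formula for the identity component appears in [Ca2].

**Lemma 4.** *Let $f$ be a polynomial in $y_j,\dots,y_n$ of degree at most $n-k$ in each $y_k$. Write $f=\sum_{l=0}^{n-j}(-y_j)^lf^{(l)}(y_{j+1},\dots,y_n)$. Then*
$$\pi_{n-1}\cdots\pi_jf=f^{(0)}(y_j,\dots,y_{n-1}), \tag{14}$$
$$\bar\pi_{n-1}\cdots\bar\pi_jf=y_j\cdots y_{n-1}\,f^{(n-j)}(y_j,\dots,y_{n-1}). \tag{15}$$

*Proof.* These polynomials form a space of dimension $(n-j+1)!$. For $z=(z_j,\dots,z_n)$, the space contains
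$$f_z=\prod_{k=j}^n g_k(y_k),\qquad g_k(y)=\prod_{a>k}(1-z_ay).$$
Let $z$ and $z'$ run over the orderings of $n-j+1$ fixed distinct nonzero numbers. Then $f_z$ is nonzero at the point $y_k=1/z'_k$ exactly when $z=z'$. So these $f_z$ form a basis, and it suffices to treat them.

We have $\pi_k(1-cy_k)=1$ and $\bar\pi_k(1-cy_k)=cy_k$. Also $g_k(y)=(1-z_{k+1}y)g_{k+1}(y)$. Hence, for $k=j,\dots,n-1$ in turn, $\pi_k$ replaces the factor $g_k(y_k)$ by $g_{k+1}(y_k)$. Likewise $\bar\pi_k$ replaces it by $z_{k+1}y_kg_{k+1}(y_k)$. Since $f_z^{(0)}=\prod_{k>j}g_k(y_k)$ and $f_z^{(n-j)}=z_{j+1}\cdots z_nf_z^{(0)}$, both formulas follow. ∎

By linearity, the lemma also holds when the coefficients of $f$ are symmetric polynomials, treated as constants.

The substitution $y_k\mapsto x_{n+1-k}$ turns $\bar\pi_k$ into $\bar\pi_{n-k}$. This gives a mirror form of (15). Let $f(x_1,\dots,x_j)$ have degree at most $k-1$ in each $x_k$, and let $f^*(x_1,\dots,x_{j-1})$ be its coefficient of $(-x_j)^{j-1}$. Then
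$$\bar\pi_1\cdots\bar\pi_{j-1}f=x_2\cdots x_j\,f^*(x_2,\dots,x_j). \tag{16}$$

**Lemma 5.** *For every $w$, we have $F_{w_nw_1\cdots w_{n-1}}(x_n,x_1,\dots,x_{n-1})=F_w(x_1,\dots,x_n)$.*

*Proof.* Both sides obey the recursion (13) for $i\le n-2$. So we may assume that $w_1<\dots<w_{n-1}$. Put $j=w_n$. By (12) and (15),
$$F_w=\bar\pi_{n-1}\cdots\bar\pi_jF_{\mathrm{id}}=e_n\,y_j\cdots y_{n-1}\prod_{k<j}P_k[k]\prod_{k>j}P_k[k-1].$$
The prefactor equals $x_nx_1\cdots x_{j-1}$.

Next apply (16) to $\prod_{k\le j}P_k[k]/x_k$. The remaining factor $x_1\cdots x_j\prod_{k>j}P_k[k]$ of $F_{\mathrm{id}}$ is symmetric in $x_1,\dots,x_j$. We obtain
$$F_{jw_1\cdots w_{n-1}}=\bar\pi_1\cdots\bar\pi_{j-1}F_{\mathrm{id}}=x_1\cdots x_j\prod_{k<j}P_k[k+1]\prod_{k>j}P_k[k].$$
Evaluating this at $(x_n,x_1,\dots,x_{n-1})$ gives $F_w$. ∎

If $w_i<w_{i+1}$, then (13) gives
$$s_iF_w=F_w+(1-x_i/x_{i+1})F_{ws_i},\qquad s_iF_{ws_i}=(x_i/x_{i+1})F_{ws_i}.$$
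With $x_i=e^{h_i}$ and $\Psi_{w^{-1}\rho}=F_w$, these are the relations (6) for $\lambda=\rho$, $\varepsilon=0$ and $i\ge1$. Lemma 5 gives the relation for $i=0$ by rotation. By Lemma 3, the vector $(F_w(1,\dots,1))_w$ is proportional to $\zeta$.

We now sum over Bruhat intervals. Let $C_v=\sum_{w\preceq v}F_w$. The standard identity $\pi_v=\sum_{w\preceq v}\bar\pi_w$ for Demazure operators gives
$$C_{vs_i}=\pi_iC_v\quad\text{if }v_i<v_{i+1}. \tag{17}$$
For a word $u$ of length $k$, let $\tilde u$ be $u$ followed by the missing letters in decreasing order. Then $w\preceq\tilde u$ if and only if $w_1\cdots w_k\preceq u$. Indeed, for $i>k$,
$$\#\{l\le i:\tilde u_l\ge c\}=\min\big(\#\{l\le k:u_l\ge c\}+i-k,\ n-c+1\big),$$
so the inequalities with $i>k$ follow from those with $i=k$.

Suppose first that $u=j_1\cdots j_k$ is increasing. Build $\tilde u$ from the identity by moving the missing letters to the last position, one at a time and largest first. When the letter $j$ is moved, it starts in position $j$ and passes only larger letters. By (17), this move applies $\pi_{n-1}\cdots\pi_j$.

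By (12) and (14), this operator replaces the factor $P_j[j]$ by $e_j$ and shifts the later factors one position to the left. The degree hypothesis of Lemma 4 persists, because position $i$ always carries either no factor or a factor $P_l[i]$ with $l\ge i$. Thus
$$C_{\tilde u}=e_1\cdots e_n\prod_{i=1}^k\frac{P_{j_i}[i]}{e_{j_i}}.$$
The case $k=0$ gives $\sum_wF_w=e_1\cdots e_n$. For a general word $u$, equation (17) now gives
$$\mathbb P(w_1\cdots w_k\preceq u)=\Big[\pi_{i_m}\cdots\pi_{i_1}\prod_{i=1}^k\frac{P_{j_i}[i]}{e_{j_i}}\Big]_{x=1}.$$

Insert the first expression in (12). The $e_l$ and the factor $x_1\cdots x_k$ commute with these operators, so we may evaluate them at $x=1$ first. What remains of $P_j[i]/e_j$ is
$$\binom nj^{-1}[t^{j-1}]\frac{(1+t)^n}{1+x_it}=\binom nj^{-1}\sum_{l=0}^{j-1}\binom{n-1-l}{j-1-l}(1-x_i)^l=f_j(x_i).$$
This proves the general formula. For increasing $u$, the event $w_1\cdots w_k\preceq u$ says exactly that $w_i\le j_i$ for all $i$, and $f_j(1)=j/n$. ∎

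## 6. Proof of Theorem D

### 6.1 Independence

We may assume that the pattern has at least one specified letter, and that its specified letters are distinct and at most $n$. Then $l-p\le n-a-p-1$, so $l<n-a$.

Write $v=w_{k+1}\cdots w_{k+l}$. Let $\mathcal U$ be the set of words of length $l$ whose letters all exceed $a$. If $u'$ has length $k$ and letters $\le a$, and $v'\in\mathcal U$, then the definition of $\preceq$ gives
$$\{w_1\cdots w_{k+l}\preceq u'v'\}=\{w_1\cdots w_k\preceq u'\}\cap\{v\preceq v'\}.$$
The permutation that sorts $u'v'$ lies in $S_k\times S_l$, so the formula of Theorem C factors. By rotation invariance, the two factors are the probabilities of the two events on the right.

The words with letters $\le a$ form a lower ideal. Möbius inversion in $u'$ therefore gives
$$\mathbb P(w_1\cdots w_k=u,\ v\preceq v')=\mathbb P(w_1\cdots w_k=u)\,\mathbb P(v\preceq v')\qquad(v'\in\mathcal U). \tag{18}$$

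To invert in $v'$ we use a parking procedure. Cars $1,\dots,l$ arrive in order. Car $i$ takes the first free spot that is at least $\max(v_i,a+1)$. Call this spot $\hat v_i$, and call the car *displaced* if $\hat v_i\ne v_i$.

**(i)** *If car $i$ is displaced, then the first $i$ cars fill the spots $a+1,\dots,\hat v_i$.*

This is clear if $v_i\le a$. Otherwise an earlier car took spot $v_i$. That car was displaced, because the letters of $v$ are distinct, and the claim follows by induction. In particular no car parks beyond $n$, so $\hat v\in\mathcal U$.

**(ii)** *For $v'\in\mathcal U$, we have $v\preceq v'$ if and only if $\hat v\preceq v'$.*

One direction follows from $v\preceq\hat v$. For the other, assume $v\preceq v'$. Fix $i$, and let $N_v(c)$ count the letters $\ge c$ among the first $i$ letters of $v$. Only thresholds $c>a$ need checking.

Let $c'\in(a,c]$ be least such that the first $i$ cars fill $c',\dots,c-1$. If $c'=a+1$, then $N_{\hat v}(c')=i=N_{v'}(c')$. Otherwise these cars leave spot $c'-1$ free, so $N_{\hat v}(c')=N_v(c')\le N_{v'}(c')$. In both cases
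$$N_{\hat v}(c)=N_{\hat v}(c')-(c-c')\le N_{v'}(c')-(c-c')\le N_{v'}(c).$$

**(iii)** *The word $v$ matches the pattern if and only if $\hat v$ does.*

If either word matches, then every car in a specified position parks at a spot $\ge a+p+2$. The other $p$ cars cannot fill the $p+1$ spots $a+1,\dots,a+p+1$. By (i), no car in a specified position is displaced. So both words match.

By (18), (ii) and Möbius inversion on $\mathcal U$, the word $\hat v$ is independent of the event $\{w_1\cdots w_k=u\}$. Together with (iii), this proves the independence statement.

### 6.2 The conjectures

As in [AL], write $E_u=\mathbb P(w_1\cdots w_k=u)$. Take $a=\max u$ in the independence statement.

- With $p=0$ we get $E_{uv}=E_uE_v$ whenever $\min v>\max u+1$. This is **Conjecture 8.5**.
- When $v$ is a single letter, this reads $E_{uv}=E_u/n$. This is **Conjecture 8.3**.
- By induction, $E_{j_1\cdots j_k}=n^{-k}$ whenever $j_{i+1}>j_i+1$ for all $i$. This is **Conjecture 8.2**.
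- Take $b-k-1$ wildcards followed by a letter $j>b-k+\max u$. Then $\mathbb P(w_1\cdots w_k=u,\ w_b=j)=E_u/n$. This is **Conjecture 8.4**.

**Conjecture 7.4** gives $E_{i,j,k}$ for all $i<j<k$. Put $A=i(n-i)$ and $A'=(i+1)(n-i-1)$. In view of the factorization above, it remains to prove
$$E_{i,i+1}=\frac{n-1+A}{n^2(n-1)}, \tag{19}$$
$$E_{i,i+1,i+2}=\frac{(n-1+A)(n-1+A')}{n^3(n-1)^2}+\frac{2AA'}{n^3(n-1)^2(n-2)}. \tag{20}$$

Write $H(a_1,\dots,a_k)=\mathbb P(w_1\le a_1,\dots,w_k\le a_k)$. For strictly increasing arguments this is $\prod_l a_l/n$. For $i\ge2$, the events defining $H(i,i)$ and $H(i,i+1,i+1)$ are $w_1w_2\preceq(i,i-1)$ and $w_1w_2w_3\preceq(i,i+1,i-1)$. Direct expansion gives
$$\phi(x):=\pi_1\big[f_{i-1}(x_1)f_i(x_2)\big]_{(x_1,x_2)=(1,x)}=\frac{(i)_2}{(n)_2}+\frac{(i)_3}{(n)_3}(1-x)+O\big((1-x)^2\big).$$
Theorem C therefore gives $H(i,i)=(i)_2/(n)_2$ and
$$H(i,i+1,i+1)=\big(\phi f_{i+1}+\phi'f_{i+1}-\phi f_{i+1}'\big)(1)=\frac{(i^3-i)(n^2-n-i)}{n^2(n-1)^2(n-2)}.$$
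It also gives $H(i,i,c)=H(i,i)\,c/n$ for $c>i$, and $H(c,i,i)=H(i,i)\,c/n$ for $c<i-1$. For $i=1$ these events are empty and the formulas still hold.

Inclusion–exclusion over four terms now gives
$$E_{i,i+1}=\frac{i^2+1}{n^2}-\frac{i(i-1)}{n(n-1)},$$
which is (19). Over eight terms it gives
$$E_{i,i+1,i+2}=\frac{2(i^2+i+1)}{n^3}+\frac{i^2(i-1)}{n^2(n-1)}-\frac{(i^3-i)(n^2-n-i)}{n^2(n-1)^2(n-2)}.$$
After multiplication by $n^3(n-1)^2(n-2)$, both this expression and the right side of (20) become
$$ni^4-2n(n-1)i^3+(n^3-5n^2+7n-4)i^2+n^2(n-1)i+2(n-1)^2(n-2)(i+1).$$
This proves (20) and completes the proof of Theorem D. ∎
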